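\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\pf}{\par\smallskip\noindent{\it Proof : }}
\newcommand{\pff}{\hfill$\square$\par\smallskip}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\EK}{E_{K_\sigma}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\Sub}{\mathrm{Sub}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\tr}{\mathrm{tr}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{conj}[prop]{Question}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}

\title{Minimality, unconditionality and the complexity of isomorphism between subspaces of a Banach space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
If a Banach space with an unconditional finite-dimensional decomposition is not isomorphic to $\ell_2$, then every $K_\sigma$ equivalence relation is Borel reducible to isomorphism between its subspaces. The same follows for every minimal space and every separable twisted Hilbert space other than $\ell_2$. In particular, the subspaces of these spaces cannot be classified by the orbits of a Polish group. This lower bound is attained by a space with an unconditional basis, and it does not extend to all non-Hilbertian spaces.
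\end{abstract}

By the theorems of W.T. Gowers \cite{G} and of R. Komorowski and N. Tomczak-Jaegermann \cite{KT}, $\ell_2$ is the only Banach space which is isomorphic to all of its subspaces. How complicated must isomorphism be between the subspaces of any other separable space? Complexity is measured here by Borel reducibility. An equivalence relation $R$ is {\em Borel reducible} to $S$ if some Borel map $f$ satisfies $xRy\Leftrightarrow f(x)Sf(y)$. A separable space is {\em ergodic} \cite{FR1} if the relation $E_0$ of eventual equality on $2^{\N}$ is Borel reducible to isomorphism between its subspaces.

A space is {\em minimal} if it embeds into each of its subspaces. Extending a result of A.M. Pelczar \cite{P}, V. Ferenczi \cite{F} obtained a minimal subspace from saturation with basic sequences that embed into their subsequences. From this he deduced a dichotomy: a separable space either is ergodic or has a minimal subspace.

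Ferenczi and C. Rosendal later showed that a space without minimal subspaces has a tight subspace \cite{FR2}. W. Cuellar Carrera, N. de Rancourt and Ferenczi \cite{CRF} proved that a non-ergodic, non-Hilbertian space has a subspace which is minimal among non-Hilbertian spaces. Ergodicity was also established for spaces which are not near Hilbert \cite{C}, and for non-Hilbertian spaces which are asymptotically Hilbertian \cite{A2} or are Orlicz sequence spaces \cite{RK}.

These results concern $E_0$, which is low in the hierarchy. Much higher lies the relation $\EK$ on $\Pi=\prod_{n\geq 1}\{0,\ldots,n\}$, given by
$$\alpha\,\EK\,\alpha'\ \Leftrightarrow\ \sup_n|\alpha_n-\alpha'_n|<\infty .$$
Every $K_\sigma$ equivalence relation on a Polish space is Borel reducible to it \cite{R2}. By a theorem of A.S. Kechris and A. Louveau \cite{KL}, it is therefore not Borel reducible to the orbit relation of any Borel action of a Polish group. Reductions of $\EK$ have been found for particular spaces, notably $c_0$ and $\ell_p$, $1\leq p<2$ \cite{FG}. For universal spaces, isomorphism between subspaces is even complete analytic \cite{FLR}, and the possibility that this holds for all non-Hilbertian spaces is raised in \cite{OR}.

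\medskip

Our main theorem (Theorem \ref{main}) is proved in the first section. For spaces with an unconditional basis or decomposition, it strengthens both sides of Ferenczi's dichotomy: {\em either $\EK$ is Borel reducible to isomorphism between subspaces, or the whole space is isomorphic to $\ell_2$.} The same alternative follows for minimal spaces, about which the dichotomy gives no information (Corollary \ref{classes}). For arbitrary spaces, the minimal subspace in the dichotomy can be taken to be $\ell_2$ (Corollary \ref{dichotomy}).

The other two sections show that the theorem is sharp in two respects. In the second section we give a space with an unconditional basis for which the complexity is exactly $\EK$ (Theorem \ref{exact}). In the third we show that, for the space with few operators of the recent preprint \cite{X}, subspaces are classified by the orbits of a Polish group (Theorem \ref{orbit}). So the unconditionality hypothesis cannot simply be dropped. Nothing else in the article depends on \cite{X}.

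\medskip

We now set the notation. The scalar field $\F$ is real or complex. Subspaces are closed, and they are infinite-dimensional unless the context indicates otherwise. The set $\Sub(X)$ of subspaces of $X$ carries the Effros Borel structure, generated by the sets $\{Y: Y\cap O\neq\emptyset\}$ with $O$ open. The $\ell_p$ norm of a scalar family is written $|\cdot|_p$.

For $E$ finite-dimensional, $d(E)$ is the Banach--Mazur distance from $E$ to a Euclidean space. We put $d_k(X)=\sup\{d(E):E\subset X,\ \dim E\leq k\}$. The space $X$ is {\em Hilbertian}, that is, isomorphic to a Hilbert space, exactly when $\sup_kd_k(X)<\infty$.

A space with an unconditional finite-dimensional decomposition (UFDD) $(X_n)$ is always renormed so that $\norm{\sum\theta_nx_n}\leq\norm{\sum x_n}$ whenever $x_n\in X_n$ and $|\theta_n|\leq1$. A {\em block} is a non-zero finitely supported vector. Blocks are {\em disjoint} if their supports are, and they then form a $1$-unconditional sequence. The {\em tail} $X_{>n}$ is the closed span of $(X_m)_{m>n}$, and its vectors are said to lie {\em beyond} $n$. The decomposition is {\em asymptotically Hilbertian} if there is $C$ such that, for each $k$, $d_k(X_{>n})\leq C$ for some $n$. If it is not, then compactness of the Banach--Mazur compacta and a small perturbation give:
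\begin{itemize}
\item[$(*)$] for every $K$ there are a finite-dimensional space $F$ with $d(F)>K$ and operators $S_i:F\to X$, $i\in\N$, with successive finitely supported ranges, such that $\norm{f}\leq\norm{S_if}\leq2\norm{f}$ for all $f\in F$.
\end{itemize}

\section{Unconditional decompositions, cross-ratios, and reductions of $\EK$.}

Say that a separable space $X$ is {\em $K_\sigma$-hard} if there is a Borel map $\alpha\mapsto Y_\alpha$ from $\Pi$ to $\Sub(X)$ for which the following are equivalent:
\begin{itemize}
\item[(i)] $\alpha\,\EK\,\alpha'$;
\item[(ii)] $Y_\alpha$ and $Y_{\alpha'}$ are isomorphic;
\item[(iii)] each of $Y_\alpha$, $Y_{\alpha'}$ is isomorphic to a complemented subspace of the other.
\end{itemize}
A separable space into which a $K_\sigma$-hard space embeds is itself $K_\sigma$-hard.

\begin{theo}\label{main}
A separable Banach space which contains a non-Hilbertian subspace with a UFDD is $K_\sigma$-hard.
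\end{theo}

We first give two constructions of a reduction. We then show that one of them is always available in a subspace.

\subsection{Two reductions.}

The first construction uses the numbers $d_k$ as invariants, as in R. Anisca's reduction of $E_0$ \cite{A2}.

\begin{prop}\label{AH}
A non-Hilbertian space with an asymptotically Hilbertian UFDD is $K_\sigma$-hard.
\end{prop}

\pf Let $C$ be the constant in the definition. Every tail is non-Hilbertian. Using Dvoretzky's theorem, we may thus choose successive, finitely supported spaces $F_1,H_1,F_2,H_2,\ldots$ as follows, where $k_n=\dim F_n$ and $D_n=d(F_n)$:
\begin{itemize}
\item $D_n\geq2^n(1+k_1+\cdots+k_{n-1})$;
\item there are a Euclidean norm $|\cdot|$ on $F_n$ and an operator $U_n:F_n\to H_n$ with $\norm{f}/D_n\leq|f|\leq\norm{f}$ and $|f|\leq\norm{U_nf}\leq2|f|$;
\item the spaces $F_m,H_m$, $m>n$, lie in a tail on which $d_{k_n}\leq C$.
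\end{itemize}
For $0\leq t\leq n$ let $F_n(t)=\{f+2^tU_nf:f\in F_n\}$, and let $Y_\alpha$ be the closed span of the spaces $F_n(\alpha_n)$. The set of $\alpha$ for which $Y_\alpha$ meets a given open set is open, so the map is Borel. If $\alpha\,\EK\,\alpha'$, then multiplying $H_n$ by $2^{\alpha'_n-\alpha_n}$ and fixing $F_n$ gives an isomorphism of $Y_\alpha$ onto $Y_{\alpha'}$.

The norm $\max(\norm{f},2^t|f|)$ lies between $\norm{f}$ and $2^t\norm{f}$, and also between $2^t|f|$ and $D_n|f|$. Its distance to a Euclidean norm is therefore $2^{-t}D_n$, and $d(F_n(t))$ is within a factor $3$ of this number.

Now take a subspace $F$ of $Y_\alpha$ of dimension at most $k_n$, and project it on the summands of index $<n$, $=n$ and $>n$. Then $d(F)$ is at most three times the largest value of $d$ on the three images. Hence
$$\tfrac13\,2^{-\alpha_n}D_n\leq d_{k_n}(Y_\alpha)\leq9C\,2^{-\alpha_n}D_n .$$
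So if $Y_\alpha$ embeds into $Y_{\alpha'}$, then $\alpha'-\alpha$ is bounded above. \pff

A {\em system} over a non-empty finite set $I$ is a family $(x^j_\iota)_{\iota\in I,\,j\in J}$ of pairwise disjoint blocks. It defines $1$-unconditional norms $N_j(a)=\norm{\sum_\iota a_\iota x_\iota^j}$ on $\F^I$.

\begin{defi}
A UFDD has {\em property (R)} if there is $C\geq1$ such that, for every $K$, every tail contains a system with $J=\{0,\ldots,4\}$ satisfying:
\begin{itemize}
\item[(R1)] $C^{-1}N_0\leq N_4\leq CN_0$;
\item[(R2)] whenever $I=I_0\cup I_1\cup I_2\cup I_3$, there are $j\leq3$ and $a$ supported in $I_j$ with $N_j(a)>K\sum_{l\leq3,\,l\neq j}N_l(a)$.
\end{itemize}
\end{defi}

\begin{prop}\label{R}
A space with a UFDD having property (R) is $K_\sigma$-hard.
\end{prop}

We shall use subspaces with a two-dimensional decomposition, of the kind built in \cite{KT} and used in \cite{A1} to distinguish complex structures. The norms $N_0,\ldots,N_3$ single out four lines in each plane. The cross-ratio of these lines will keep the coordinates of $\Pi$ apart, and the weight given to $N_4$ will record the value of $\alpha_n$.

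Let $V=\F^2$, with its Euclidean norm $|\cdot|$. For $\mu\in\{0\}\cup[3,4]$ put
$$v_0^\mu=(\mu,1),\quad v_1^\mu=(0,1),\quad v_2^\mu=(-1,0),\quad v_3^\mu=(1,1),$$
and $\phi^\mu_j=\det(\cdot,v_j^\mu)$. At $(s,t)$ these four functionals take the values $s-\mu t$, $s$, $t$ and $s-t$. Let $\Lambda_\mu$ be the union of the lines $\F v_j^\mu=\ker\phi_j^\mu$. For $w\in V$ and $\psi\in V^*$ let
$$\beta_\mu(w,\psi)=\max\{|\psi(z)|:\ |\phi_l^\mu(z)|\leq|\phi_l^\mu(w)|\mbox{ for }0\leq l\leq3\}.$$
The constraints hold for $z=w$, and also whenever $|z|\leq\dist(w,\Lambda_\mu)$. So
\begin{equation}\label{beta}
\beta_\mu(w,\psi)\geq|\psi(w)|\quad\mbox{and}\quad\beta_\mu(w,\psi)\geq\dist(w,\Lambda_\mu)\,|\psi| .
\end{equation}

\begin{lemm}\label{trace}
For each $\eta>0$ there is $\kappa(\eta)\geq1$ with the following property. If $\lambda\in[3,4]$, $\mu\in\{0\}\cup[3,4]$ and $|\lambda-\mu|\geq\eta$, then for all operators $A,B$ on $V$,
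$$|\tr(BA)|\leq\kappa(\eta)\sum_{j=0}^3\beta_\mu(Av_j^\lambda,\phi_j^\lambda B).$$
\end{lemm}

\pf Otherwise there are $\lambda_k\to\lambda$, $\mu_k\to\mu\neq\lambda$ and $A_k,B_k$ with $\tr(B_kA_k)=2$, for which the four terms of the sum tend to $0$. Apply the first inequality in (\ref{beta}) for $j=1,2,3$. It shows that the off-diagonal entries of $B_kA_k$, and the difference of its diagonal entries, tend to $0$. Thus $B_kA_k\to Id$. Replacing $(A_k,B_k)$ by $(t_kA_k,B_k/t_k)$, we may assume that $|\det A_k|=1$.

Write $\phi_j^{\lambda_k}B_kA_k=\det(\cdot,u_{jk})$, so that $u_{jk}\to v_j^\lambda$. Then $|\phi_j^{\lambda_k}B_k|=|A_ku_{jk}|$, and (\ref{beta}) gives
\begin{equation}\label{lines}
\dist(A_kv_j^{\lambda_k},\Lambda_{\mu_k})\,|A_ku_{jk}|\to0,\qquad0\leq j\leq3 .
\end{equation}

Suppose that a subsequence of $(A_k)$ converges. The limit is invertible, and by (\ref{lines}) it maps the four lines of $\Lambda_\lambda$ into $\Lambda_\mu$. If $\mu=0$ this is impossible, since $\Lambda_0$ has only three lines. If $\mu\in[3,4]$, the cross-ratios of the lines of $\Lambda_\mu$, in the various orders, are $\mu^{\pm1}$, $(1-\mu)^{\pm1}$ and $(1-1/\mu)^{\pm1}$. None of them equals $\lambda$, which is again a contradiction.

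So we may assume that $\norm{A_k}\to\infty$ and that $A_k/\norm{A_k}$ converges to an operator $A$, necessarily of rank one. Choose $j\neq j'$ with $Av_j^\lambda\neq0$ and $Av_{j'}^\lambda\neq0$. The vectors $w_k=A_kv_j^{\lambda_k}$ and $w'_k=A_kv_{j'}^{\lambda_k}$ have norms of order $\norm{A_k}$. By (\ref{lines}), their distances to $\Lambda_{\mu_k}$ are $o(1/\norm{A_k})$. Both of their directions tend to the range of $A$, while the angles between distinct lines of $\Lambda_{\mu_k}$ are bounded below. So for large $k$ the same line is nearest to both, and hence $\det(w_k,w_k')\to0$. But $|\det(w_k,w_k')|=|\det(v_j^{\lambda_k},v_{j'}^{\lambda_k})|\geq1$. \pff

The {\em plane of type $\mu$} on five disjoint blocks $y^0,\ldots,y^4$ is the image of $V$ under the map
$$v\mapsto\sum_{l=0}^3\phi_l^\mu(v)\,y^l+\phi_2^\mu(v)\,y^4 .$$
A {\em plane space} is the closed span of a finite or countable family of planes, all of whose blocks are disjoint. The planes form a $1$-unconditional decomposition of it. We write its elements as families of vectors of $V$, and operators between plane spaces as matrices of operators on $V$. The vector $(a_\iota v)_\iota$ is denoted by $a\otimes v$, and the functional $(v_\iota)\mapsto\sum b_\iota\phi(v_\iota)$ by $b\otimes\phi$.

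\begin{lemm}\label{diag}
Let $G$ be a plane space over a finite set $I$, and let $Z$ be a plane space whose $i$-th plane has type $\mu_i$. For all operators $A:G\to Z$ and $B:Z\to G$, and all $a,b\in\R_+^I$, $v\in V$, $\phi\in V^*$,
$$\sum_{\iota,i}a_\iota b_\iota\,\beta_{\mu_i}(A_{i\iota}v,\phi B_{\iota i})\leq9\,\norm{A}\,\norm{B}\,\norm{a\otimes v}\,\norm{b\otimes\phi}.$$
\end{lemm}

\pf We use Khintchine's inequality $|c|_2\leq\sqrt3\,\mathbb E|\sum\epsilon_\iota c_\iota|$, where the $\epsilon_\iota$ are independent signs. Put
$$s_{il}=\Big(\sum_\iota a_\iota^2\,|\phi_l^{\mu_i}(A_{i\iota}v)|^2\Big)^{1/2}.$$
Let $z=(z_i)\in Z$ be finitely supported, with $|\phi_l^{\mu_i}(z_i)|\leq s_{il}$ for all $i,l$. On each block, the coefficient of $z$ has modulus at most $\sqrt3$ times the mean modulus of the coefficient of $A(\epsilon a\otimes v)$. So $\norm{z}\leq\sqrt3\,\norm{A}\,\norm{a\otimes v}$.

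Every $f\in Z^*$ satisfies $\sum_i|f(z_i)|\leq\norm{f}\norm{z}$, where $z_i$ is placed in the $i$-th plane. Taking $f=B^*(\epsilon b\otimes\phi)$ and averaging, we get
\begin{equation}\label{square}
\sum_i\Big(\sum_\iota b_\iota^2\,|\phi B_{\iota i}z_i|^2\Big)^{1/2}\leq3\,\norm{A}\,\norm{B}\,\norm{a\otimes v}\,\norm{b\otimes\phi}.
\end{equation}

Now fix $i$. Let $V_i\subset V$ be the common kernel of those $\phi_l^{\mu_i}$ for which $s_{il}=0$. Give it the Euclidean norm $q$ defined by $q^2=\sum_{s_{il}>0}|\phi_l^{\mu_i}|^2/s_{il}^2$. When $a_\iota>0$, the maximum defining $\beta_{\mu_i}(A_{i\iota}v,\phi B_{\iota i})$ is attained at some $w_\iota\in V_i$, and $\sum_\iota a_\iota^2q(w_\iota)^2\leq4$. By the Cauchy--Schwarz inequality,
\begin{align*}
\sum_\iota a_\iota b_\iota\,\beta_{\mu_i}(A_{i\iota}v,\phi B_{\iota i})
&\leq2\Big(\sum_\iota b_\iota^2\,q^*(\phi B_{\iota i})^2\Big)^{1/2}\\
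&\leq2\sqrt2\,\Big(\sum_\iota b_\iota^2\,|\phi B_{\iota i}z_i|^2\Big)^{1/2}.
\end{align*}
Here $q^*$ is the dual norm, and $z_i$ is a suitable member of a $q$-orthonormal basis of $V_i$ (or $0$ if $V_i=\{0\}$). Since $|\phi_l^{\mu_i}(z_i)|\leq s_{il}$, we may apply (\ref{square}) to any finitely many of these vectors. As $6\sqrt2<9$, the lemma follows. \pff

\noindent{\it Proof of Proposition \ref{R} : } Let
$$\lambda_n=3+\frac1n,\qquad\kappa_n=\kappa\Big(\frac1{n(n+1)}\Big),\qquad K_n=2^n\kappa_n .$$
Choose successive systems, the $n$-th of which satisfies (R1), and (R2) with $K=K_n$. Let $G_n(\tau)$ be the plane space formed by the planes of type $\lambda_n$ on the blocks $x_\iota^0,\ldots,x_\iota^3,\tau x_\iota^4$ of the $n$-th system. Let $Y_\alpha$ be the closed span of the spaces $G_n(2^{-\alpha_n}/\kappa_n)$. As before, this defines a Borel map. If $\alpha\,\EK\,\alpha'$, then rescaling the blocks $x^4_\iota$ gives an isomorphism of $Y_\alpha$ onto $Y_{\alpha'}$.

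Suppose now that $Y_\alpha$ is isomorphic to a complemented subspace of $Y_{\alpha'}$. It suffices to show that $\alpha-\alpha'$ is bounded above. Fix $n$, and put $\tau=2^{-\alpha_n}/\kappa_n$, $\tau'=2^{-\alpha'_n}/\kappa_n$ and $G=G_n(\tau)$. The identity of $G$ factors through $Y_{\alpha'}$, and the product of the norms of the factors is at most a constant $M$ independent of $n$.

Write $Y_{\alpha'}=Z^1\oplus G_n(\tau')$, where $Z^1$ is spanned by the summands of index $\neq n$. Let $Z^2$ be the plane space formed by the planes of type $0$ on the blocks $x_\iota^0,\ldots,x_\iota^4$ of the $n$-th system. By (R1), the formal identity $G_n(\tau')\to Z^2$ has norm at most $(5+4C)/\tau'$, and its inverse has norm at most $5+4C$. So $Id_G=B^1A^1+B^2A^2$, with $A^r:G\to Z^r$, $B^r:Z^r\to G$ and
$$\norm{A^1}\,\norm{B^1}\leq M,\qquad\norm{A^2}\,\norm{B^2}\leq(5+4C)^2M/\tau' .$$
Write $v_j,\phi_j$ for $v_j^{\lambda_n},\phi_j^{\lambda_n}$, let $\mu_i$ be the types of the planes of $Z^1$, and put
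$$D_j(\iota)=\kappa_n\sum_i\beta_{\mu_i}(A^1_{i\iota}v_j,\phi_jB^1_{\iota i})+\kappa(3)\sum_i\beta_0(A^2_{i\iota}v_j,\phi_jB^2_{\iota i}).$$
Each diagonal entry of $Id_G$ has trace $2$, so Lemma \ref{trace} gives $\sum_{j\leq3}D_j(\iota)\geq2$. Thus the sets $I_j=\{\iota:D_j(\iota)\geq1/2\}$ cover $I$.

Let $j$ and $a\geq0$ be given by (R2). Choose $b\geq0$, of norm one in the dual of $N_j$, with $\sum a_\iota b_\iota=N_j(a)$. Then $\norm{b\otimes\phi_j}\leq1$. Moreover $\phi_j(v_j)=0$, $N_0(a)\leq N_j(a)$ and $1/K_n\leq\tau$, so
$$\norm{a\otimes v_j}\leq4\sum_{l\leq3,\,l\neq j}N_l(a)+\tau N_4(a)\leq(4+C)\,\tau N_j(a).$$
Since $\kappa_n\leq1/\tau'$, Lemma \ref{diag} gives
$$\tfrac12N_j(a)\leq\sum_\iota a_\iota b_\iota D_j(\iota)\leq9M\big(1+\kappa(3)(5+4C)^2\big)(4+C)\,\frac{\tau}{\tau'}\,N_j(a).$$
Hence $2^{\alpha_n-\alpha'_n}=\tau'/\tau$ is bounded independently of $n$. \pff

\subsection{Two sources of property (R).}

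\begin{prop}\label{sums}
The following spaces are $K_\sigma$-hard: $c_0$; $\ell_p$ for $1\leq p<\infty$, $p\neq2$; and every non-Hilbertian $\ell_2$-sum of a sequence of finite-dimensional spaces.
\end{prop}

\pf Let $W$ be a $1$-unconditional norm on $\F^m$ for which the unit vectors have norm one. Suppose that some $c\geq0$ with $|c|_2=1$ satisfies
\begin{equation}\label{far}
W(c)>12K\quad\mbox{or}\quad W(c)<1/(6K).
\end{equation}
Let $I=\{1,\ldots,m\}^4$, with coordinates $\iota_0,\ldots,\iota_3$. Put
$$N_j(a)=W\big((|a1_{\{\iota_j=r\}}|_2)_{r\leq m}\big)\quad(j\leq3),\qquad N_4=N_0 .$$
Up to relabelling, each of these is the norm of $W(\ell_2^{m^3})$. We check that they satisfy (R2). Let $I=I_0\cup\cdots\cup I_3$.

In the first case of (\ref{far}), let $b\geq0$ be a norming functional for $c$, and consider the probability $\omega_r=b_rc_r/W(c)$. Some $I_j$ has $\omega^4$-measure at least $1/4$. So it meets some line in direction $j$ in a set $S$ with $\omega(S)\geq1/4$. Let $a$ be $c1_S$ on this line and zero elsewhere. Then $N_j(a)\geq W(c)/4$, while $N_l(a)=|a|_2\leq1$ for the three other $l\leq3$.

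In the second case take $\omega_r=c_r^2$. Some $I_j$ meets some slice $\{\iota_j=r\}$ in a set of $\omega^3$-measure at least $1/4$. Let $a_\iota=\prod_{l\neq j}c_{\iota_l}$ on this set and $a_\iota=0$ elsewhere. Then $N_j(a)=|a|_2\geq1/2$, while $N_l(a)\leq W(c)$ for the three other $l\leq3$.

Consequently, an $\ell_p$-sum or $c_0$-sum of spaces $W(\ell_2^{m^3})$, with $K\to\infty$ and each space repeated five times, has a basis with property (R). By Proposition \ref{R}, it remains to embed such a sum. For $\ell_p$ and $c_0$ we take $W=|\cdot|_p$ and $W=|\cdot|_\infty$ respectively, and apply Dvoretzky's theorem.

Let $X$ be a non-Hilbertian $\ell_2$-sum of finite-dimensional spaces. By Proposition \ref{AH} we may assume $(*)$. For $F$ as in $(*)$, each $\ell_2^n(F)$ $2$-embeds into every tail of $X$ with finite supports. So each finite-dimensional subspace of $L_2(F)$ $4$-embeds in the same way. By Kwapie\'n's theorem \cite{Kw}, $d(F)$ is at most the product of the Gaussian type $2$ and cotype $2$ constants of $F$. If $d(F)$ is large enough, there are thus unit vectors $f_1,\ldots,f_m\in F$ for which
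$$W(c)=\Big\|\sum_rc_rg_rf_r\Big\|_{L_2(F)}$$
satisfies (\ref{far}), the $g_r$ being independent standard $\F$-valued Gaussian variables. For independent copies $g_{ri}$, $i\leq m^3$, the vectors $g_{ri}f_r$ span $W(\ell_2^{m^3})$ isometrically in $L_2(F)$. Placing copies of these spaces successively in $X$ gives the required $\ell_2$-sum. \pff

The second source of (R) is a failure of $\ell_p$ estimates. Fix a UFDD and $p\in[1,\infty]$, and put $C_0=50$. An {\em $n$-family} is a sequence of $n$ disjoint blocks $y_i$ such that, for all $a$,
$$C_0^{-1}|a|_p\leq\Big\|\sum a_iy_i\Big\|\leq C_0|a|_p .$$
The vector $n^{-1/p}\sum y_i$ is then called an {\em $n$-average}. If the indices are grouped into disjoint non-empty sets $D$, the vectors $|D|^{-1/p}\sum_{i\in D}y_i$ again form a family. In particular, an $n$-average is an $n'$-average whenever $n'$ divides $n$.

For $K\geq C_0$, let $\mathcal U_K$ and $\mathcal L_K$ be the smallest sets of finite sequences $\sigma=(\sigma_m)$ of successive blocks which obey the following rules.
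\begin{itemize}
\item $\sigma\in\mathcal U_K$ if $\norm{\sum c_m\sigma_m}>K|c|_p$ for some $c$. Also $\sigma\in\mathcal U_K$ if for every $n$ there is an $n$-family $(y_i)$ beyond $n$ with $\sigma^\frown y_i\in\mathcal U_K$ for all $i$.
\item $\sigma\in\mathcal L_K$ if $K\norm{\sum c_m\sigma_m}<|c|_p$ for some $c$. Also $\sigma\in\mathcal L_K$ if for every $n$ there is an $n$-average $y$ beyond $n$ with $\sigma^\frown y\in\mathcal L_K$.
\end{itemize}
In each set, the members given by the first rule are called {\em terminal}. The empty sequence is not terminal. The sets are generated by transfinite induction, so each member has an ordinal rank. For a non-terminal member, the extensions in the second rule can be chosen of smaller rank. Both sets decrease as $K$ increases.

\begin{prop}\label{games}
If $\emptyset\in\mathcal U_K$ for all $K$, or if $\emptyset\in\mathcal L_K$ for all $K$, then the UFDD has property (R).
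\end{prop}

\pf A system with $J=\{1,\ldots,r\}$ is said to have {\em order $r$}. For such a system, call sets $I_1,\ldots,I_r\subset I$ {\em $K$-tame} if, for every $j$ and every $a$ supported in $I_j$,
$$N_j(a)\leq K\Big(|a|_p+\sum_{l\neq j}N_l(a)\Big).$$
We prove one claim under each hypothesis, by induction on $r$. In both claims $K\geq1$ and $0<\delta\leq1$ are arbitrary, and for $r=0$ one takes $I$ to be a point.

\medskip
\noindent{\bf Claim 1.} {\em Under the first hypothesis, every tail contains a system of order $r$ such that $\sum_j\norm{x_\iota^j}\leq\delta$ for all $\iota$, and such that no $K$-tame sets cover $I$.}
\medskip

Let $\theta=\delta/(2C_0)$ and $K'=2K/\theta$. We grow a tree in $\mathcal U_{K'}$ from the root $\emptyset$, treating its non-terminal nodes one at a time, level by level. At the $m$-th such node $\sigma$ we make two choices, each in the given tail and beyond all blocks chosen before. First we choose a system of order $r-1$, over a new set $I^\sigma$, for the parameters $2K$ and $2^{-m}\delta$. Then we choose a family $(y_\iota)_{\iota\in I^\sigma}$ such that each $\sigma^\frown y_\iota$ lies in $\mathcal U_{K'}$ and has smaller rank than $\sigma$. These extensions are the children of $\sigma$.

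By K\"onig's lemma the tree is finite. Let $I$ be the disjoint union of the sets $I^\sigma$. Keep the blocks $x_\iota^j$, $j<r$, of the chosen systems, and put $x_\iota^r=\theta y_\iota$. Then $\sum_j\norm{x_\iota^j}\leq\delta$.

Suppose that $K$-tame sets $I_1,\ldots,I_r$ cover $I$. On $I^\sigma$ we have $N_r\leq|\cdot|_p$, so the traces of $I_1,\ldots,I_{r-1}$ on $I^\sigma$ are $2K$-tame. Hence $I_r$ meets every $I^\sigma$. We may therefore go from the root to a terminal node using only indices in $I_r$. This gives $a$ supported in $I_r$, with at most one non-zero coordinate in each $I^\sigma$, such that $N_r(a)>\theta K'|a|_p=2K|a|_p$. But
$$\sum_{l<r}N_l(a)\leq|a|_\infty\sum_m2^{-m}\delta\leq|a|_p ,$$
which contradicts tameness.

\medskip
The second hypothesis forces $p<\infty$. Indeed, decreasing the rank from $\emptyset$ leads to a terminal sequence of averages. As averages have norm at least $1/C_0$, this is impossible for $p=\infty$.

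\medskip
\noindent{\bf Claim 2.} {\em Under the second hypothesis, every tail contains a system of order $r$ for which there is $u\in(0,1]^I$, with $|u|_p=1$ and all $u_\iota^p$ rational, such that $\sum_jN_j(u)\leq\delta$, and $|u1_{I_1\cup\cdots\cup I_r}|_p\leq\delta$ for all $K$-tame sets.}
\medskip

Let $\theta=2C_0K$ and $K'=2\theta/\delta$. For $m=1,2,\ldots$ we again make two choices, in the given tail and beyond all earlier blocks. First we choose a system of order $r-1$, over a new set $I^m$ and with vector $u^m$, for the parameters $K(1+C_0\theta)$ and $2^{-m-1}\delta$. Then we take a large common denominator $n$ of the numbers $(u_\iota^m)^p$, and choose an $n$-average $y_m$ such that $(y_1,\ldots,y_m)$ lies in $\mathcal L_{K'}$ with smaller rank than its predecessor.

Group the family defining $y_m$ into sets of sizes $n(u_\iota^m)^p$. This gives $y_m=\sum_{\iota\in I^m}u_\iota^mz_\iota$ for a family $(z_\iota)_{\iota\in I^m}$. Put $x_\iota^r=\theta z_\iota$. For $a$ supported in $I^m$ we then have
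\begin{equation}\label{cell}
2K|a|_p\leq N_r(a)\leq C_0\theta|a|_p .
\end{equation}

We stop on reaching a terminal sequence. There is then $c$ with $|c|_p=1$ and $\theta\norm{\sum c_my_m}<\delta/2$. We may assume that each $c_m$ is positive and each $c_m^p$ is rational. Let $I=\bigcup I^m$ and $u=\sum c_mu^m$. Then $N_r(u)<\delta/2$ and $\sum_{j<r}N_j(u)\leq\sum_m2^{-m-1}\delta\leq\delta/2$.

Let $I_1,\ldots,I_r$ be $K$-tame. By (\ref{cell}), the traces of $I_1,\ldots,I_{r-1}$ on $I^m$ are $K(1+C_0\theta)$-tame, so $|u^m1_{I_1\cup\cdots\cup I_{r-1}}|_p\leq\delta/2$. For $a=u^m1_{I_r}$ we have $2K|a|_p\leq N_r(a)\leq K(|a|_p+\delta/2)$, so $|a|_p\leq\delta/2$. Thus $|u^m1_{I_1\cup\cdots\cup I_r}|_p\leq\delta$ for each $m$, and the same bound follows for $u$.

\medskip
To conclude, apply the relevant claim with $r=3$ and $\delta=1/(4K)$. Either hypothesis provides arbitrarily long families in every tail. So we may add two families $(x_\iota^0)_{\iota\in I}$ and $(x_\iota^4)_{\iota\in I}$ to the system, and (R1) holds with $C=C_0^2$.

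Let $I=I_0\cup\cdots\cup I_3$. If $I_1,I_2,I_3$ are not $K$-tame, the inequality in (R2) holds with constant $K/C_0$ for some $j\geq1$. If they are $K$-tame, let $a$ be a unit coordinate vector supported in $I_0$ (Claim 1), or let $a=u1_{I_0}$ (Claim 2). Then $N_0(a)\geq1/(2C_0)$ and $\sum_{l=1}^3N_l(a)\leq\delta$, so the inequality holds for $j=0$. As $K$ was arbitrary, (R) follows. \pff

\subsection{Proof of the main theorem.}

Say that a UFDD is {\em near $\ell_2$} if for every $\epsilon>0$ there is $C_\epsilon$ such that all successive normalized blocks $y_1,\ldots,y_k$ satisfy
\begin{equation}\label{near}
C_\epsilon^{-1}k^{1/2-\epsilon}\leq\norm{y_1+\cdots+y_k}\leq C_\epsilon k^{1/2+\epsilon}.
\end{equation}
The next lemma is a form of Krivine's theorem in which one blocking works for all vectors of a space at once. Exponential weights like those below were used for Orlicz functions by de Rancourt and O. Kurka \cite{RK}.

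\begin{lemm}\label{krivine}
Let $X$ have a UFDD which is near $\ell_2$ and not asymptotically Hilbertian, and take $p=2$. For all $n$ and $K$ there are a finite-dimensional space $E$ with $d(E)>K$ and operators $J_i:E\to X$, $i\in\N$, with successive finitely supported ranges, such that for each unit vector $e\in E$, any $n$ of the vectors $J_ie$ form an $n$-family.
\end{lemm}

\pf Call a norm $\nu$ on $c_{00}$ {\em admissible} if it is $1$-unconditional, is invariant under spreading, and satisfies (\ref{near}) with the constants of $X$. For a finite sequence $u$ and $a\in\F^n$, let $a*u$ be the concatenation of $a_1u,\ldots,a_nu$. We first find a single $u\neq0$ such that, for all admissible $\nu$ and all $a$ with $|a|_2=1$,
\begin{equation}\label{universal}
\tfrac1{40}\,\nu(u)\leq\nu(a*u)\leq7\,\nu(u).
\end{equation}

We evaluate $\nu$ on finitely supported functions on $[0,1)$ by listing their values in order. For $s\geq0$, let $f_s$ equal $2^{-s/2}$ on the odd multiples of $2^{-s-1}$, and $0$ elsewhere. These functions have disjoint supports, and $2^{t/2}f_{s+t}$ is a sum of $2^t$ successive copies of $f_s$. So (\ref{near}) gives $\nu(f_s)\leq C_\epsilon2^{\epsilon|s-L|}\nu(f_L)$ for all $s$ and $L$. Fix $k$ with $2^k\geq16n^2$. For $L\geq k$ put $c_s=2^{-|s-L|/k}$ and
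$$u=\sum_{s=0}^{2L}c_sf_s,\qquad u'=\sum_{s=k}^{2L}c_sf_s,\qquad h=\sum_{s=0}^{k-1}c_sf_s+\sum_{s=2L+1}^{2L+k}c_sf_s .$$
With $\epsilon=1/(2k)$ we get $\nu(h)\leq2kC_\epsilon2^{-\epsilon(L-k)}\nu(u)$. Fix $L$, independently of $\nu$, so that $\nu(h)\leq\nu(u)/2$. Then $\nu(u')\geq\nu(u)/2$.

Let $Q$ be a half-open dyadic interval of length $2^{-t}$, with $t\leq k$. Let $u_Q$ be the affine copy of $u$ on $Q$, multiplied by $|Q|^{1/2}$. Then $u_Q=1_Q\sum_{s=t}^{2L+t}c_{s-t}f_s$. As $1/2\leq c_{s-t}/c_s\leq2$, we have pointwise
\begin{equation}\label{pointwise}
\tfrac12\,u'1_Q\leq u_Q\leq2(u+h)1_Q .
\end{equation}

Suppose first that $a$ has at most $n$ coordinates, all at least $1/(2n)$, and that $|a|_2=1$. Divide $[0,1)$ into consecutive half-open intervals $R_i$ of lengths $a_i^2$. Choose dyadic intervals $Q_i\subset R_i$ with $a_i^2/4<|Q_i|\leq a_i^2/2$, and let $w=\sum u_{Q_i}$. Then $\nu(w)\leq\nu(a*u)\leq2\nu(w)$, and (\ref{pointwise}) gives $\nu(w)\leq3\nu(u)$.

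For the lower bound, note that the dyadic intervals of length $|Q_i|$ cut $R_i$ into at most five pieces. Choose at most one piece in each $R_i$, and translate it into $Q_i$ by a multiple of $|Q_i|$. This preserves the order of the points. It also preserves the values of $u'$, which has period $2^{-k}$. Hence $\nu(u')\leq5\nu(u'1_{\bigcup Q_i})\leq10\nu(w)$. Altogether,
$$\nu(u)/20\leq\nu(a*u)\leq6\nu(u).$$
For general $a$ with $|a|_2=1$, the coordinates of modulus less than $1/(2n)$ have $\ell_1$ norm at most $1/2$, and the others have $\ell_2$ norm at least $1/2$. So (\ref{universal}) follows from unconditionality and the triangle inequality.

Now list the non-zero values of $u$ as $(u_1,\ldots,u_m)$. Take $F$ and $(S_i)$ as in $(*)$, with $d(F)>2K|u|_1/|u|_\infty$. By Ramsey's theorem we may pass to a subsequence so that, for each $r$, $\norm{\sum_{l\leq r}S_{i_l}x_l}$ converges as $i_1\to\infty$, $i_1<\cdots<i_r$, uniformly for $x_1,\ldots,x_r$ in the unit ball of $F$. For each $x\neq0$ in $F$, the norm $\nu_x(a)=\lim\norm{\sum a_lS_{i_l}x}$ is admissible.

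Let $E$ be $F$ with the norm $x\mapsto\nu_x(u)$. This norm lies between $|u|_\infty\norm{x}$ and $2|u|_1\norm{x}$, so $d(E)>K$. By (\ref{universal}) and uniform convergence, the operators $J_i=\sum_{l\leq m}u_lS_{im+l}$ have the required property once finitely many of them are discarded. \pff

\noindent{\it Proof of Theorem \ref{main} : } We may assume that $X$ itself is non-Hilbertian and has a UFDD. By Propositions \ref{AH} and \ref{R}, we may also assume that this UFDD is not asymptotically Hilbertian and fails (R). We show that $X$ contains one of the spaces of Proposition \ref{sums}.

Fix $p$ for the moment. By Proposition \ref{games} there is $K$ with $\emptyset\notin\mathcal U_K\cup\mathcal L_K$. Call a finite sequence of successive blocks {\em good} if it lies in neither set. A good sequence $\sigma$ satisfies $|c|_p/K\leq\norm{\sum c_m\sigma_m}\leq K|c|_p$ for all $c$. Moreover, the second rule fails at $\sigma$ for some integer in the case of $\mathcal U_K$, and for some integer in the case of $\mathcal L_K$. Taking a large common multiple of these integers, we obtain:
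\begin{itemize}
\item[$(\dagger)$] for each finite set $\Sigma$ of good sequences there is $n$ such that, for each $\sigma\in\Sigma$, every $n$-family beyond $n$ which consists of $n$-averages has a member $y$ with $\sigma^\frown y$ good.
\end{itemize}
Note that grouping turns an $n^2$-family into an $n$-family of $n$-averages.

\medskip
{\em Case 1: the UFDD is not near $\ell_2$.} For some $\epsilon$, (\ref{near}) fails for every constant. It does so in every tail, because at most $n$ of the $y_i$ meet the first $n$ coordinates. Concatenating counterexamples gives a block basis which is not near $\ell_2$. Its closed span is a Banach lattice. Let $p_0$ be the supremum of the $r$ for which this lattice has an upper $r$-estimate, and let $q_0$ be the infimum of the $r$ for which it has a lower $r$-estimate. Then $p_0$ and $q_0$ are not both equal to $2$.

Krivine's theorem for lattices (\cite{Kr}, see also \cite{S}) states that, for $p\in\{p_0,q_0\}$ and every $n$, the lattice contains $n$ disjoint vectors $2$-equivalent to the basis of $\ell_p^n$. Take such a $p\neq2$. After truncating these vectors and discarding those which start too early, we have families of every length in every tail. By $(\dagger)$ there is an infinite sequence all of whose initial segments are good. It spans $\ell_p$, or $c_0$ if $p=\infty$.

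\medskip
{\em Case 2: the UFDD is near $\ell_2$.} Take $p=2$. We choose inductively finite-dimensional spaces $F_m$ with $d(F_m)>m$, operators $T_m:F_m\to X$ of norm at most $C_0$, and finite $2^{-m-1}/(C_0K)$-nets $\mathcal N_m$ in the unit spheres of the $F_m$. We require that every sequence $(T_1e_1,\ldots,T_me_m)$ with $e_l\in\mathcal N_l$ be good.

At step $m$, let $n$ be given by $(\dagger)$ for the finitely many such sequences $\sigma$ of length $m-1$. Apply Lemma \ref{krivine} with $n^2$ and $m$ to get a space $F_m$ and operators $J_i$, and choose $\mathcal N_m$. Put $J'_i=n^{-1/2}\sum_{l=1}^nJ_{in+l}$. For a unit vector $e$, any $n$ of the vectors $J'_ie$ form an $n$-family of $n$-averages. So for each $\sigma$ and each $e\in\mathcal N_m$, the sequence $\sigma^\frown J'_ie$ is good for all but finitely many $i$. We let $T_m=J'_i$ for $i$ large enough.

For arbitrary unit vectors $e_m\in F_m$ and finitely supported $c$, approximation from the nets gives
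$$\frac1{2K}\,|c|_2\leq\Big\|\sum c_mT_me_m\Big\|\leq2K|c|_2 .$$
So $X$ contains the non-Hilbertian space $(\sum F_m)_2$. \pff

\subsection{Minimal spaces and twisted Hilbert spaces.}

Recall that $X$ is a {\em twisted Hilbert space} if it has a Hilbertian subspace $H$ such that $X/H$ is Hilbertian.

\begin{coro}\label{classes}
A separable non-Hilbertian space $X$ is $K_\sigma$-hard in each of the following cases:
\begin{itemize}
\item[(a)] $X$ is minimal;
\item[(b)] $X$ embeds into a space with a UFDD;
\item[(c)] $X$ is a twisted Hilbert space.
\end{itemize}
\end{coro}

\pf (a) A hereditarily indecomposable space does not embed into any of its proper subspaces \cite{GM}, so $X$ contains no such space. By Gowers' dichotomy \cite{G}, $X$ has a subspace with an unconditional basis. This subspace contains a copy of $X$, so it is not Hilbertian.

(b) The intersection of $X$ with each tail is non-Hilbertian. A gliding hump argument gives finite-dimensional spaces $F_m\subset X$, with $d(F_m)\to\infty$, which are as close as we wish to successive finitely supported spaces. They form a UFDD of their closed span.

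(c) Renorm $X$ so that $H$ is a Hilbert space. Let $q:X\to\ell_2$ be an operator with kernel $H$ such that $\dist(x,H)\leq\norm{qx}$. Let $X_0\subset X$ have finite codimension, and let $\epsilon>0$. Take a finite-dimensional $F\subset X_0$ with $d(F)$ large. Take $X_1\subset X_0$ of finite codimension such that $\norm{f}\leq2\norm{f+x}$ for $f\in F$ and $x\in X_1$, and a linear isometry $U:qF\to H\cap X_1$. The space $E=\{f+3\epsilon^{-1}Uqf:f\in F\}$ is $2(1+3\norm{q}/\epsilon)$-isomorphic to $F$, and $\dist(e,H)\leq\epsilon\norm{e}$ on $E$. So $X_0$ contains spaces $E$ with $d(E)$ arbitrarily large whose unit spheres are within $\epsilon$ of $H$.

We now choose $F_m\subset X$ with $d(F_m)>m$, and mutually orthogonal finite-dimensional $H_m\subset H$, such that the unit sphere of $F_m$ is within $2^{-m-2}$ of $H_m$. At step $m$, extend the orthogonal projection of $H$ onto $H_1+\cdots+H_{m-1}$ to a finite-rank operator $P$ on $X$. Apply the above with $X_0=\ker P$ and $\epsilon$ small, to get $F_m$. If $e\in F_m$ is close to $h\in H$, then it is close to $h-Ph$, so compactness provides $H_m$. The closed span of the $F_m$ is isomorphic to $(\sum F_m)_2$. \pff

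The ergodicity of the spaces in (a) and in (c) was asked about in \cite{C} and \cite{RK} respectively. For general spaces, Ferenczi's dichotomy takes the following form.

\begin{coro}\label{dichotomy}
Let $X$ be a separable Banach space. Either $X$ is $K_\sigma$-hard, or every subspace of $X$ contains $\ell_2$ or a hereditarily indecomposable space. In particular:
\begin{itemize}
\item[(a)] $X$ is ergodic or $\ell_2$-saturated;
\item[(b)] if $X$ is saturated with basic sequences which embed into their subsequences, then $X$ is $K_\sigma$-hard or $\ell_2$-saturated.
\end{itemize}
\end{coro}

\pf The first statement follows from Theorem \ref{main} and Gowers' dichotomy. For (a), $K_\sigma$-hard spaces are ergodic, and so are hereditarily indecomposable spaces \cite{R1}. For (b), every subspace of $X$ contains a minimal space by \cite{F}, Theorem 1.1, and Corollary \ref{classes}(a) applies. \pff

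\section{A space of complexity exactly $\EK$.}

\begin{theo}\label{exact}
There is a non-Hilbertian space with an unconditional basis for which isomorphism between subspaces is Borel bireducible with $\EK$.
\end{theo}

Together with Theorem \ref{main}, this identifies $\EK$ as the least complexity of a non-Hilbertian space with an unconditional basis. The example is an $\ell_2$-sum of the kind studied by W.B. Johnson \cite{J}, and the decomposition of its subspaces in Step 1 below goes back to his work.

\begin{lemm}\label{split}
For all $k$ and $\epsilon>0$ there are $m$ and $\delta>0$ with the following property. Let $d_m(Z)\leq1+\delta$, and let $Z_0\subset Z$ have codimension $j\leq k$. Then there is an isomorphism $U:Z\to\ell_2^j\oplus_2Z_0$ with $\norm{U},\norm{U^{-1}}\leq1+\epsilon$ and $Uz=(0,z)$ for $z\in Z_0$.
\end{lemm}

\pf All error terms below tend to $0$ with $\delta$, uniformly in $Z$. Lift a $\delta$-net of the unit sphere of $Z/Z_0$ to vectors of norm at most $1+\delta$. Their span $W$ has dimension at most some $m=m(k,\delta)\geq2$. Each $\xi\in Z/Z_0$ has a preimage in $W$ of norm at most $(1+o(1))\norm{\xi}$.

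Choose a Euclidean norm on $W$ which is $(1+\delta)$-equivalent to the given one, and let $L$ be the orthogonal complement of $W\cap Z_0$ in $W$. Then $Z=L\oplus Z_0$, and $\norm{x}\leq(1+o(1))\dist(x,Z_0)$ for $x\in L$. If $x\in L$ and $z\in Z_0$ are non-zero, their span is $(1+\delta)$-Euclidean, and the last inequality shows that they are almost orthogonal in it. So $\norm{x+z}^2=(1+o(1))(\norm{x}^2+\norm{z}^2)$. Since $d(L)\leq1+\delta$, the lemma follows. \pff

\noindent{\it Proof of Theorem \ref{exact} : } Let $X=(\sum X_n)_2$, where $X_n=\ell_{p_n}^{k_n}$ and $p_n>2$. We have $d_m(X_{>n})\leq\sup_{l>n}d_m(X_l)$, and $d_m(\ell_p)\leq m^{1/2-1/p}$ for $p>2$ \cite{L}. So we may choose $p_1,k_1,p_2,k_2,\ldots$ in turn so that $d(X_n)\geq n$, and so that $X_{>n}$ satisfies the hypothesis of Lemma \ref{split} for $k=k_1+\cdots+k_n$ and $\epsilon=2^{-n}$. All subspaces of $X_{>n}\oplus_2\ell_2$ then satisfy it too.

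By Theorem \ref{main}, it remains to reduce isomorphism on $\Sub(X)$ to a $K_\sigma$ equivalence relation. For $Y\in\Sub(X)$ put $Y^n=Y\cap X_{>n}$ and $G_n(Y)=Y^{n-1}/Y^n$, a space of dimension at most $k_n$. For finite-dimensional $G$ and $G'$, let $\rho(G,G')$ be the Banach--Mazur distance between $G\oplus_2\ell_2$ and $G'\oplus_2\ell_2$.

\medskip
{\em Step 1: $Y$ is isomorphic to $(\sum G_n(Y))_2$.} Let $Z$ be the projection of $Y^{n-1}$ on $X_{>n}$, and apply Lemma \ref{split} with $Z_0=Y^n$. The map $Id\oplus U$ sends $Y^{n-1}$ into $(X_n\oplus_2\ell_2^j)\oplus_2Y^n$ and fixes $Y^n$. So its range has the form $G\oplus_2Y^n$. Thus $Y^{n-1}=F_n\oplus Y^n$ for some $F_n$, and this is an $\ell_2$-sum up to a factor $(1+2^{-n})^2$ in each direction.

It follows that the $F_n$ are uniformly isomorphic to the $G_n(Y)$, and that the decompositions $Y=F_1\oplus\cdots\oplus F_n\oplus Y^n$ are uniformly $\ell_2$-sums. The components $f_n$ of a vector $y\in Y$ are therefore square summable, and $y-\sum f_n\in\bigcap Y^n=\{0\}$.

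\medskip
{\em Step 2: $Y$ and $\tilde Y$ are isomorphic if and only if $\sup_n\rho(G_n(Y),G_n(\tilde Y))<\infty$.} By Step 1, $Y$ has a complemented copy of $\ell_2$. So it is isomorphic to $Y\oplus\ell_2$, and hence to $(\sum(G_n(Y)\oplus_2\ell_2))_2$. This proves sufficiency.

Conversely, let $T:Y\to\tilde Y$ be an isomorphism. All constants below are independent of $n$. The space $Z_1=Y^{n-1}\cap T^{-1}\tilde Y^{n-1}$ has codimension at most $k_1+\cdots+k_{n-1}$ in $Y^{n-1}$, and so does $TZ_1$ in $\tilde Y^{n-1}$. By Lemma \ref{split}, $Y^{n-1}\oplus_2\ell_2$ and $\tilde Y^{n-1}\oplus_2\ell_2$ are uniformly isomorphic. So with $Z=Y^n\oplus_2\ell_2$ and $\tilde Z=\tilde Y^n\oplus_2\ell_2$, there are uniform isomorphisms
$$S:G_n(Y)\oplus_2Z\to G_n(\tilde Y)\oplus_2\tilde Z .$$
The space $Z_0=Z\cap S^{-1}\tilde Z$ has codimension at most $k_n$ in $Z$, and so does $SZ_0$ in $\tilde Z$. Passing to quotients, $G_n(Y)\oplus_2(Z/Z_0)$ is uniformly isomorphic to $G_n(\tilde Y)\oplus_2(\tilde Z/SZ_0)$. By Lemma \ref{split} the two quotients are uniformly Euclidean, and necessity follows.

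\medskip
{\em Step 3: the reduction.} Let $P$ be the projection of $X$ onto $X_1\oplus\cdots\oplus X_n$. By reflexivity, the image $P(B_Y)$ of the unit ball of $Y$ is compact. It meets an open set $O$ exactly when $Y$ meets $\{x:\norm{x}<1,\ Px\in O\}$, so it is a Borel function of $Y$. Intersection is a Borel operation on compact sets, so $B_n(Y)=X_n\cap P(B_Y)$ is also a Borel function of $Y$. This set is the unit ball of a copy of $G_n(Y)$.

Fix a finite list $\mathcal F_n$ of spaces such that each space of dimension at most $k_n$ is $2$-isomorphic to one of them. Let $\pi_n(Y)$ be the first $F\in\mathcal F_n$ such that $u(B_F)\subset B_n(Y)\subset2u(B_F)$ for some injective linear $u:F\to X_n$. For each $F$ this is a $K_\sigma$ condition on $B_n(Y)$, so $\pi_n$ is Borel. By Step 2, the map $(\pi_n)_n$ reduces isomorphism to the equivalence relation $\sup_n\rho(F_n,F'_n)<\infty$ on the compact space $\prod\mathcal F_n$. This relation is $K_\sigma$. \pff

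\section{Spaces with few operators and actions of Polish groups.}

It is natural to ask whether every separable non-Hilbertian space is $K_\sigma$-hard. The following result shows that a lack of operators prevents this.

\begin{theo}\label{orbit}
Let $X$ have a separable dual. Assume that every operator from a subspace of $X$ into $X$ is a compact perturbation of a multiple of the inclusion. Then isomorphism on $\Sub(X)$ is Borel reducible to the orbit relation of a Borel action of a Polish group. In particular, $\EK$ is not Borel reducible to it.
\end{theo}

\pf By \cite{FOS}, a space with separable dual embeds into an $\mathcal L_\infty$-space with separable dual. (In the complex case, embed the underlying real space and complexify.) So we may assume that $X$ lies in such a space $W$. By \cite{LR}, every compact operator from a subspace of $W$ into $W$ extends to a compact operator on $W$.

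The compact operators on $W$ form a separable space. So the invertible operators of the form $Id+K$, with $K$ compact, form a Polish group $\Gamma$ in the norm topology. Its natural action on $\Sub(W)$ is Borel. It suffices to show that isomorphic subspaces $Y,Y'$ of $X$ lie in the same orbit.

An isomorphism of $Y$ onto $Y'$ is not compact, so after rescaling it is the inclusion plus a compact operator. It therefore extends to an operator $S=Id+K$ on $W$, with $K$ compact. Then $S$ is Fredholm of index zero, and $\ker S\cap Y=\{0\}$. Let $F$ be a complement of the range of $S$. Choose an operator $R:W\to F$ which vanishes on $Y$ and maps $\ker S$ bijectively onto $F$. The operator $S+R$ is injective and has index zero. So it belongs to $\Gamma$, and it maps $Y$ onto $Y'$. The last assertion follows from \cite{KL}. \pff

In \cite{X} a reflexive space is constructed in which every operator from a subspace into the space is a compact perturbation of a multiple of the inclusion. Its separable subspaces are non-Hilbertian and satisfy the hypotheses of Theorem \ref{orbit}. Thus Theorem \ref{main} does not extend to all non-Hilbertian spaces.

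We do not have a characterization of the $K_\sigma$-hard spaces. Among non-Hilbertian spaces with a minimal subspace, Corollary \ref{classes} leaves only the following case undecided.

\begin{conj}
Is every separable non-Hilbertian space which contains $\ell_2$ $K_\sigma$-hard?
\end{conj}

\end{document}
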